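\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The exact blow-up rate]{The exact blow-up rate for rough dynamic interfaces and for general Dirichlet forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

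\begin{abstract}
We study nonnegative solutions of a parabolic transmission problem with measurable conductivity and a convex source $h$ on a fractal interface, which carries a nonlocal dynamic boundary condition. In the whole Sobolev subcritical range we prove that $\partial_tu\ge(1-\eps)h(u)-C_\eps$ for every $\eps>0$. Hence a solution either stays bounded or blows up at exactly the rate of the equation $y'=h(y)$, constant included. The same rate holds for $\partial_tu+Au=h(u)$, where $A$ is the generator of any symmetric Dirichlet form with a Sobolev inequality. The proof rests on a Lyapunov functional which is defined by an obstacle problem and stays bounded up to the blow-up time.
\end{abstract}
\maketitle

\section{Introduction}

This paper describes how nonnegative solutions of the transmission problem
\begin{align}
&\partial_tu-\operatorname{div}(\bD\nabla u)+f(u)=0&&\text{in }(0,T)\times(\Omega\setminus\Sigma),\label{p1}\\
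&dN_{\bD}(u)+(\partial_tu+\beta u+\Theta u)\,d\mu=h(u)\,d\mu&&\text{on }(0,T)\times\Sigma,\label{p2}
\end{align}
become unbounded. Here $\Omega\subset\R^N$, $N\ge2$, is a bounded domain, and mixed Dirichlet and Neumann conditions are imposed on $\partial\Omega\setminus\Sigma$. The matrix $\bD$ is symmetric, bounded, measurable and uniformly elliptic. The interface $\Sigma$ is a $d$-set with measure $\mu$ and $N-2<d<N$, and $N_{\bD}(u)$ is the jump of the conormal derivative across it. The nonlocal operator $\Theta$ has a symmetric measurable kernel comparable to $|x-y|^{-d-2s}$, with $0<s<1$.

Gal and Warma \cite{GW} developed the theory of this problem. They obtained strong solutions, attractors when the sink $f$ dominates the source $h$, and sufficient conditions for blow-up. Their results do not say how fast a solution blows up, or whether global solutions are bounded when $h$ dominates. For smooth dynamic boundaries the large time behavior was studied in \cite{FQ}.

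For the model equation $\partial_tu=\Delta u+u^p$ with $(N-2)p<N+2$ the answers are classical. Global solutions obey a priori bounds \cite{Gi}, and the blow-up time depends continuously on the data \cite{Q03}. In convex domains Giga and Kohn \cite{GK1,GK2,GK3} proved the type I bound $u\le C(T-t)^{-1/(p-1)}$. They also showed that at each blow-up point $(T-t)^{1/(p-1)}u$ tends to
\[
\kappa:=(p-1)^{-1/(p-1)}.
\]
Merle and Zaag \cite{MZ} sharpened this to $|\partial_tu-u^p|\le\eps u^p+C_\eps$. The type I bound in smooth nonconvex domains was completed only recently, by Quittner \cite{Q21} for nonnegative solutions and by Miura, Takahashi and Zhanpeisov \cite{MTZ} for solutions of any sign. Nonlinearities without scale invariance are treated in \cite{Ch,FII}.

These results on the rate rely on the Gaussian monotonicity formula, on Pohozaev identities or on Liouville theorems. Such tools use the dilation structure of the Laplacian, and they are hard to transfer even to $(-\Delta)^{1/2}$ on $\R^N$. For that operator Deng, Sire, Wei and Wu \cite{DSWW} obtained the rate when $N\le4$ and $p$ lies below a certain exponent, which for $N\ge2$ is smaller than the Sobolev exponent. For general Markov semigroups there are criteria for blow-up \cite{LSZ,MP}, but we know of no upper bound for the rate.

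We show that the dilation structure is not needed. To state the model case, let $h(\tau)=\tau^p$ and $f(\tau)=c\tau^q$ with $c\ge0$ and $1\le q\le p$. Assume that $p>1$ is subcritical for the interface, that is,
\begin{equation}\label{sub}
(d-\alpha)p<d+\alpha,\qquad\alpha:=\max\{2s,\ d+2-N\}.
\end{equation}
In the plane this allows every $p>1$. We prove that every nonnegative solution satisfies, for each $\eps>0$ and away from $t=0$,
\begin{equation}\label{i1}
\partial_tu\ge(1-\eps)u^p-C_\eps .
\end{equation}
It follows that either $T=\infty$ and $u$ is bounded in terms of $\|u(0)\|_\infty$, or
\begin{equation}\label{i2}
\lim_{t\uparrow T}\,(T-t)^{1/(p-1)}\|u(t)\|_\infty=\kappa .
\end{equation}
We also prove \eqref{i1} and \eqref{i2} for solutions of $\partial_tu+Au=u^p$ that blow up, where $A$ is the generator of \emph{any} symmetric Dirichlet form whose domain embeds in $L^r$ for some $r>p+1$. No volume doubling, Harnack inequality or locality is assumed. This covers measurable coefficients on arbitrary open sets, all fractional Laplacians, and diffusions on fractals. The condition $r>p+1$ is sharp, and $u^p$ may be replaced by convex functions that are not close to any power. For measurable coefficients we also recover the Giga--Kohn limit at every interior blow-up point. We do not treat sign-changing solutions, sinks that grow faster than $h$, or the inequality opposite to \eqref{i1}.

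The main new tool is the \emph{deficit} $\cD(u)=E(u)-\inf_{v\le u}E(v)$, where $E$ is the energy. Like $E$, it decreases along the flow. Unlike $E$, it is nonnegative, so it stays bounded when $u$ blows up. It is modelled on the one-sided minimizing property of mean convex mean curvature flow \cite{Wh,DL}, and the proof of its monotonicity uses the idea of the Lewy--Stampacchia inequality \cite{LS}.

We use the deficit to control the function $\delta h(u)-\partial_tu$, which Friedman and McLeod \cite{FM} employed with small $\delta$ for solutions that increase in time. In the subcritical range, a bounded deficit makes the linearized operator almost nonnegative on the set where this function is positive. This step uses the truncation method of \cite{BCLS} and the ground state representation of \cite{FS}. The convexity of $h$ then gives an $L^2$ bound for $(\delta h(u)-\partial_tu)^+$, first for a small $\delta$ and then, in finitely many steps, for any $\delta<1$.

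Section \ref{s2} sets up the forms and the solutions, and Section \ref{s3} treats the deficit. The inequality \eqref{i1} is proved in Section \ref{s4}. Its consequences for blow-up are drawn in Section \ref{s5}.

\section{Some preliminary results}\label{s2}

\subsection{Functional framework}

Let $X$ be a locally compact separable metric space with a Radon measure $m$. Let $(\cE,\cF)$ be a symmetric Dirichlet form on $L^2(X,m)$, and let $A\ge0$ be the associated self-adjoint operator. We write $\cE(v)=\cE(v,v)$, $\|v\|_Y$ for the norm of $L^2(Y,m)$, and $\|v\|=\|v\|_X$. Unmarked integrals are taken over $X$ with respect to $m$.

Add an isolated point to $X$, at which all functions are set equal to zero. By \cite[Section 1.4]{FOT} there are symmetric positive measures $j_t$ on pairs of points such that
\begin{equation}\label{two}
\cE_t(v,w):=\frac1t\int(v-e^{-tA}v)\,w=\iint(v-\tilde v)(w-\tilde w)\,dj_t ,\qquad v,w\in L^2.
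\end{equation}
Here $v$ and $\tilde v$ denote the values at the two points. As $t\downarrow0$, $\cE_t(v,w)$ tends to $\cE(v,w)$ if $v,w\in\cF$, and to $\int(Av)w$ if $v\in D(A)$ and $w\in L^2$. Thus every inequality between products of differences gives an inequality for $\cE$. In particular,
\begin{equation}\label{sv}
\cE(v,v^+)\ge\cE(v^+),\qquad\cE\big(v,(v^+)^{k-1}\big)\ge\tfrac2k\,\cE\big((v^+)^{k/2}\big),
\end{equation}
the latter for bounded $v$ and $k\ge2$. A Lipschitz function of finitely many elements of $\cF$ belongs to $\cF$ if it vanishes at the origin. We shall also use the algebraic identity
\begin{equation}\label{gs}
(u\phi-\tilde u\tilde\phi)^2=u\tilde u\,(\phi-\tilde\phi)^2+(u-\tilde u)(u\phi^2-\tilde u\tilde\phi^2).
\end{equation}

Fix $p>1$. The source $h$ and the sink $f$ satisfy the following conditions.
\begin{itemize}
\item[(H)] $h\in C^1[0,\infty)\cap C^2(0,\infty)$, $h(0)=h'(0)=0$, $h'>0$ on $(0,\infty)$, and
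\[
0<a_0\le\frac{\tau h''(\tau)}{h'(\tau)}\le a_1\quad(\tau>0),\qquad h(\tau)\le C\tau^p\quad(\tau\ge1).
\]
\item[(F)] $f\in C^1[0,\infty)$ is convex and nondecreasing, $f(0)=0$, and $f/h$ is nonincreasing.
\end{itemize}
Both functions are extended by zero to $\tau<0$. Integrating (H) gives, for $0\le\theta\le1$ and $\tau\ge0$,
\begin{equation}\label{hp}
h(\tau)\le\tau h'(\tau)\le(1+a_1)h(\tau),\qquad h'(\theta\tau)\ge\theta^{a_1}h'(\tau),\qquad h(\theta\tau)\ge\theta^{1+a_1}h(\tau).
\end{equation}
Moreover $h(\tau)\ge c\tau^{1+a_0}$ for $\tau\ge1$, and $f(\tau)\le C(\tau+h(\tau))$ for $\tau\ge0$.

Let $S\subset X$ be a Borel set and $b:S\to[1,b_1]$ a measurable function. We study
\begin{equation}\label{eq}
\partial_tu+Au=g(u):=1_S\,b\,h(u)-1_{X\setminus S}\,f(u),\qquad u(0)=u_0\ge0,
\end{equation}
in two settings. The first is the following.
\begin{itemize}
\item[(I)] $S=X$, and $\cF\hookrightarrow L^r(X,m)$ for some $r\in(p+1,\infty)$.
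\end{itemize}

\subsection{The dynamic boundary condition on a rough interface}\label{s22}

Let $\Omega\subset\R^N$ be a bounded domain with the $W^{1,2}$-extension property. Let $\Sigma\subset\overline\Omega$ be compact, and let $\mu$ be a measure on $\Sigma$ with
\[
c\rho^d\le\mu(B(x,\rho))\le C\rho^d\qquad(x\in\Sigma,\ 0<\rho\le1),\qquad\alpha_0:=d+2-N\in(0,2).
\]
The trace maps $W^{1,2}(\Omega)$ boundedly into $L^r(\Sigma,\mu)$ when $2\le r<\infty$ and $(N-2)r<2d$; see \cite{JW} and \cite[Theorem 2.5]{GW}. Let $\Gamma_D\subset\partial\Omega$ be closed with $\mu(\Gamma_D)=0$. We denote by $W^{1,2}_{0,\Gamma_D}$ the closure in $W^{1,2}(\Omega)$ of the functions that are continuous on $\overline\Omega$ and vanish on $\Gamma_D$. For $0\le\beta\in L^\infty(\Sigma,\mu)$ put
\[
\cE(v)=\int_\Omega\bD\nabla v\cdot\nabla v\,dx+\int_\Sigma\beta v^2d\mu+\iint_{\Sigma\times\Sigma}K(x,y)\,(v(x)-v(y))^2\,d\mu\,d\mu .
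\]
The kernel $K$ is symmetric and comparable to $|x-y|^{-d-2s}$. We also allow $K=0$, in which case $\alpha:=\alpha_0$ in \eqref{sub}. With the domain $\cF=\{v\in W^{1,2}_{0,\Gamma_D}:\cE(v)<\infty\}$, this is a Dirichlet form on $L^2(X,m)$ for $X=\overline\Omega$ and $m=1_\Omega dx+\mu$, as in \cite[Section 2.2]{GW}. Our second setting is:
\begin{itemize}
\item[(II)] $\cE$ is this form, $S=\Sigma$, and \eqref{sub} holds.
\end{itemize}
For $b=1$, equation \eqref{eq} is then the variational formulation of \eqref{p1}--\eqref{p2}.

\begin{lemma}\label{emb}
\emph{(a)} In both settings there are $r_0>2$ and $r>p+1$ such that
\begin{equation}\label{sob}
\|v\|^2+\|v\|_{L^{r_0}(X)}^2+\|v\|_{L^r(S)}^2\le C\big(\cE(v)+\|v\|_S^2\big),\qquad v\in\cF.
\end{equation}
\emph{(b)} In setting \emph{(II)}, let $d_\Sigma=\operatorname{dist}(\cdot,\Sigma)$. For all bounded $v,w\in W^{1,2}(\Omega)$ with $w\ge1$,
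\begin{equation}\label{layer}
\int_{\{wd_\Sigma\le1\}}w^2v^2\,dx\le C\int_\Omega\big(|\nabla v|^2+v^2|\nabla\log w|^2\big)dx+C\int_\Sigma w^{\alpha_0}v^2\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
(a) Only (II) needs proof. Since $\Omega$ is connected and $W^{1,2}(\Omega)$ embeds compactly in $L^2(\Omega)$,
\begin{equation}\label{poi}
\|v\|_{W^{1,2}(\Omega)}^2\le C\int_\Omega|\nabla v|^2dx+C\|v\|_\Sigma^2 .
\end{equation}
If $\alpha=\alpha_0$, then $d-\alpha=N-2$, and the Sobolev and trace theorems give \eqref{sob}. If $\alpha=2s$, let $v_i(x)$ be the $\mu$-average of $v$ over $B(x,2^{-i})$. By Jensen's inequality the norms of $v_{i+1}-v_i$ in $L^2(\mu)$ and $L^\infty(\mu)$ are at most $C2^{-is}\cE(v)^{1/2}$ and $C2^{i(d/2-s)}\cE(v)^{1/2}$. The norms in $L^r(\mu)$ are therefore summable when $(d-2s)r<2d$. By \eqref{sub} this holds for some $r>p+1$.

(b) Extend $v$ to $\R^N$. Let $B$ be a ball of radius $\rho\le1$ centered on $\Sigma$, and let $\bar v$ be the Lebesgue average of $v$ over $2B$. The rescaled trace and Poincar\'e inequalities give
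\[
\rho^{-\alpha_0}\int_B(v-\bar v)^2d\mu+\rho^{-2}\int_{2B}(v-\bar v)^2dx\le C\int_{2B}|\nabla v|^2dx.
\]
We eliminate $\bar v$ using $\mu(B)\ge c\rho^d$, sum over a maximal $\rho$-separated set of centers, and apply \eqref{poi}. This yields
\[
\rho^{-2}\int_{\Omega\cap\{d_\Sigma\le\rho\}}v^2dx\le C\int_\Omega|\nabla v|^2dx+C\rho^{-\alpha_0}\|v\|_\Sigma^2 .
\]
Let $\chi$ be Lipschitz, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Apply the last inequality to $v\chi(\log_2w-i)$ with $\rho=2^{-i}$, and sum over $i\ge0$.
\end{proof}

\subsection{Strong solutions}

From now on we assume (H), (F), and either (I) or (II). By \eqref{sob} and \cite[Section 2.4]{Dav}, $e^{-tA}$ maps $L^2$ boundedly into $L^\infty$ for $t>0$.

\begin{proposition}\label{loc}
For $0\le u_0\in L^2\cap L^\infty$, problem \eqref{eq} has a unique maximal mild solution $u\in C([0,T);L^2)$ that is bounded on compact subintervals of $[0,T)$. It is nonnegative, and $\|u(t)\|_\infty\to\infty$ as $t\uparrow T$ if $T<\infty$. On compact subintervals of $(0,T)$ the function $z:=\partial_tu$ is bounded and belongs to $H^1(L^2)\cap L^2(D(A))\subset C(\cF)$, and
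\begin{equation}\label{zeq}
\partial_tz+Az=g'(u)z .
\end{equation}
For every $R>0$ there is $t_R>0$ with the following property. If $\|u_0\|+\|u_0\|_\infty\le R$ and $0<t_0\le t_R$, then $T>t_R$, and $\cE(u(t_0))$ and the norms of $u(t_0)$ and $z(t_0)$ in $L^2\cap L^\infty$ are bounded in terms of $R$ and $t_0$.
\end{proposition}

\begin{proof}
Existence, uniqueness, the blow-up alternative and the time $t_R$ come from the usual contraction argument, as in \cite[Section 3]{GW}. Testing with $u^-$ gives $u\ge0$. Since $A$ is self-adjoint, $\sqrt t\,z$ is locally in $L^2(L^2)$ and $t\,\cE(u(t))$ is locally bounded on $[0,T)$, with uniform bounds on $[0,t_R]$. The difference quotients of $u$ in time solve linear equations with locally bounded potentials. Maximal $L^2$ regularity therefore gives the stated Sobolev regularity of $z$ and \eqref{zeq}. Finally, $|z(t)|\le e^{L(t-\tau)}e^{-(t-\tau)A}|z(\tau)|$, where $L$ bounds $|g'(u)|$ on $[\tau,t]$. This gives the bounds for $z$.
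\end{proof}

\section{A Lyapunov functional}\label{s3}

Let $G(x,\cdot)$ be the primitive of $g(x,\cdot)$ that vanishes on $(-\infty,0]$, and set $E(v)=\frac12\cE(v)-\int G(v)$.

\begin{definition}
The \emph{deficit} of a bounded function $0\le u\in\cF$ is
\[
\cD(u)=E(u)-\inf\{E(v):v\in\cF,\ v\le u\}.
\]
\end{definition}

Since $G(x,\cdot)$ increases on $S$ and is nonpositive off $S$, we have $0\le\cD(u)\le\frac12\cE(u)+\int_{X\setminus S}uf(u)$. The next result uses neither the convexity nor the growth of $f$ and $h$.

\begin{theorem}\label{lyap}
Along a solution of \eqref{eq}, $\cD(u(t))$ is locally Lipschitz on $(0,T)$, and
\[
\frac d{dt}\cD(u(t))\le-\|(\partial_tu(t))^-\|^2\qquad\text{for a.e. }t\in(0,T).
\]
\end{theorem}

\begin{proof}
\emph{Step 1 (The obstacle problem).} Fix $t$, and write $u=u(t)$ and $z=z(t)$. Since $E(v^+)\le E(v)$, we may restrict the infimum to a set of the form $\{0\le v\le u,\ \cE(v)\le C\}$. This set is compact in $L^2$. Indeed, $\|v-e^{-\tau A}v\|^2\le\tau\cE(v)$, the operator $e^{-\tau A}1_Y$ is Hilbert--Schmidt when $m(Y)<\infty$, and $\|v\|_{X\setminus Y}\le\|u\|_{X\setminus Y}$. Hence there is a minimizer $u-\psi$ with $0\le\psi\le u$, and $\psi=\psi_t$ is bounded in $\cF$ locally uniformly in $t$. Using $Au=g(u)-z$, minimality gives
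\begin{equation}\label{vi}
L(\varphi):=\cE(\psi,\varphi)+\int\big(z-g(u)+g(u-\psi)\big)\varphi\ge0
\end{equation}
for every $\varphi\in\cF$ such that $\varphi\ge-n\psi$ for some $n$.

\emph{Step 2 (A bound for $L(z)$).} Let $\varphi_n=(z-n\psi)^+$. Then $\varphi_n-z\ge-n\psi$, so $L(z)\le L(\varphi_n)$. By \eqref{sv},
\[
n\,\cE(\psi,\varphi_n)=\cE(z,\varphi_n)-\cE(z-n\psi,\varphi_n)\le\cE(z,\varphi_n)-\cE(\varphi_n)\le\tfrac14\cE(z).
\]
Also $\varphi_n\to z^+1_{\{\psi=0\}}$ in $L^2$. Letting $n\to\infty$ gives $L(z)\le\|z^+\|^2$.

\emph{Step 3 (Differentiation).} Put $\Gamma_t(\tau)=E(u(\tau))-E(u(\tau)-\psi_t)$. Then $\Gamma_t(\tau)\le\cD(u(\tau))$, with equality at $\tau=t$. The derivative
\[
\Gamma_t'(\tau)=\cE(\psi_t,z(\tau))-\int\big(g(u(\tau))-g(u(\tau)-\psi_t)\big)z(\tau)
\]
is bounded when $t$ and $\tau$ lie in a compact subinterval of $(0,T)$. On that interval $\cD(u(\cdot))=\sup_t\Gamma_t$ is therefore Lipschitz. At a point $t$ of differentiability its derivative equals $\Gamma_t'(t)=L(z)-\|z\|^2\le-\|z^-\|^2$.
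\end{proof}

\section{A pointwise bound for the time derivative}\label{s4}

The following is the main result of the paper.

\begin{theorem}\label{main}
Assume \emph{(H)}, \emph{(F)}, and either \emph{(I)} or \emph{(II)}. Let $\eps\in(0,1)$, $R>0$ and $0<t_0<t_1\le\infty$, where $t_1<\infty$ if $m(X)=\infty$. Then there is a constant $C$ such that every solution of \eqref{eq} with $\|u_0\|+\|u_0\|_\infty\le R$ satisfies
\begin{equation}\label{mainineq}
\partial_tu(t)\ge(1-\eps)\,h(u(t))-C\qquad m\text{-a.e., for }t_0\le t<\min\{T,t_1\}.
\end{equation}
\end{theorem}

We may assume $t_0\le t_R$. By Proposition \ref{loc} and Theorem \ref{lyap} there is $D_0=D_0(R,t_0)>0$ with $\cD(u(t))\le D_0$ on $[t_0,T)$. Constants in this section may depend on $R$, $t_0$ and the auxiliary parameters, but not on $t$ or on the solution unless this is stated. We reuse the letter $\eps$ for auxiliary parameters.

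Fix $t\in[t_0,T)$ and suppress it from the notation. For $0<\delta<1$ put
\[
\xi_\delta=(\delta h(u)-z)^+,\qquad V=1_S\,b\,h'(u),\qquad W=h(u)/u,\qquad\Lambda=b_1(1+a_1).
\]
Quotients by $u$ are set equal to zero where $u=0$. By \eqref{hp}, $W\le V\le\Lambda W$ on $S$. We define
\begin{align*}
\cQ(\varphi,\psi)&=\cE(\varphi,\psi)+\int_{X\setminus S}f'(u)\varphi\psi,&
\cC(\varphi)&=\int(Au)\,h'(u)\varphi-\cE(h(u),\varphi),\\
\cN_\delta(\varphi)&=\cQ(\varphi)+\delta\,\cC(\varphi),&
\cR(\varphi)&=\|\varphi\|_S^2+\int_{X\setminus S}(1+W)\varphi^2,
\end{align*}
where $\cQ(\varphi)=\cQ(\varphi,\varphi)$, and we set $\cM_\delta=\cN_\delta(\xi_\delta)+\int V\xi_\delta^2$.

The linear functional $\cC$ measures the gain from convexity. For $A=-\Delta$ it equals $\int h''(u)|\nabla u|^2\varphi$. In general, let $B(\sigma,\tau)=h(\sigma)-h(\tau)-h'(\tau)(\sigma-\tau)\ge0$. Then \eqref{two} gives
\begin{equation}\label{cc}
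\cC(\varphi)=\lim_{\tau\downarrow0}\iint\big(\varphi B(\tilde u,u)+\tilde\varphi B(u,\tilde u)\big)\,dj_\tau ,
\end{equation}
so $\cC(\varphi)\ge0$ when $\varphi\ge0$.

Since $u\ge0$ at all times, $z=0$ a.e.\ on $\{u=0\}$. Hence $u>0$ a.e.\ on $\{\xi_\delta>0\}$. On that set $z<\delta h(u)$, and the equation gives
\begin{equation}\label{Au}
Au\ge(1-\delta)Wu\quad\text{on }S\cap\{\xi_\delta>0\},\qquad Au\ge-C(1+W)u\quad\text{on }\{\xi_\delta>0\}\setminus S,
\end{equation}
where $C$ depends only on $f$ and $h$.

\begin{lemma}\label{evo}
For a.e.\ $t$ and all $k\ge2$, the function $\xi=\xi_\delta$ satisfies
\begin{equation}\label{ev}
\frac12\frac d{dt}\|\xi\|^2+\cN_\delta(\xi)\le\int V\xi^2,\qquad
\frac d{dt}\int\xi^k+2\,\cE(\xi^{k/2})\le k\int V\xi^k .
\end{equation}
\end{lemma}

\begin{proof}
Let $J=\delta h(u)-z$. By \eqref{eq} and \eqref{zeq}, for $\varphi\in\cF$,
\[
\int\varphi\,\partial_tJ+\cE(J,\varphi)+\delta\,\cC(\varphi)=\int g'(u)J\varphi+\delta\int(h'g-g'h)(u)\,\varphi .
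\]
The function $h'g-g'h$ vanishes on $S$. Off $S$ it equals $f'h-fh'$, which is nonpositive by (F). Take $\varphi=\xi^{k-1}$ and use \eqref{sv}.
\end{proof}

Our task is to absorb $\int V\xi^2$ into $\cN_\delta(\xi)$. The next lemma does so on the part where $\xi$ is small compared with $h(u)$.

\begin{lemma}\label{conv}
There is $C_0$, depending only on $f$ and $h$, with the following property. Let $\varphi\in\cF$ with $0\le\varphi\le\xi_\delta$, let $\ell>0$ and $0<\theta\le1$, and put $\zeta=\min\{\varphi,\ell h(u)\}$. Then
\begin{align}
\cE(\zeta)&\le\cE(\varphi)+C_0\ell\,\cC(\varphi),\label{c1}\\
\frac{1-\delta}\Lambda\int V\zeta^2&\le\theta\,\cE(\varphi)+\frac{C_0\ell}\theta\,\cC(\varphi)+C_0\cR(\varphi).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
By symmetry it suffices to consider pairs of points with $u\ge\tilde u$ and $u>0$. Put $\omega=1-\tilde u/u\in[0,1]$. By (H) and \eqref{hp}, $h''\ge c\,h(u)/u^2$ on $[u/2,u]$. Integrating Taylor's remainder over the upper half of $[\tilde u,u]$ gives $B(\tilde u,u)\ge c\,h(u)\omega^2$. Since $\zeta^2\le\ell h(u)\varphi$,
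\begin{equation}\label{om}
\omega^2\zeta^2\le C\ell\,\varphi B(\tilde u,u).
\end{equation}
We claim that
\begin{equation}\label{dz}
|\zeta-\tilde\zeta|\le\max\{|\varphi-\tilde\varphi|,\ (1+a_1)\omega\zeta\}.
\end{equation}
If $\zeta<\tilde\zeta$, then $\zeta<\ell h(u)$, so $\zeta=\varphi$ and $\tilde\zeta-\zeta\le\tilde\varphi-\varphi$. If $\zeta\ge\tilde\zeta=\tilde\varphi$, then $\zeta-\tilde\zeta\le\varphi-\tilde\varphi$. In the remaining case $\zeta\ge\tilde\zeta=\ell h(\tilde u)\ge(1-\omega)^{1+a_1}\zeta$, and Bernoulli's inequality applies. This proves \eqref{dz}. Now \eqref{c1} follows from \eqref{cc}, \eqref{om} and \eqref{dz}. Next,
\[
(u-\tilde u)\Big(\frac{\zeta^2}u-\frac{\tilde\zeta^2}{\tilde u}\Big)\le\omega(\zeta^2-\tilde\zeta^2)\le2\omega\zeta|\zeta-\tilde\zeta|\le\theta(\zeta-\tilde\zeta)^2+\frac{\omega^2\zeta^2}\theta .
\]
Hence $\int(Au)\zeta^2/u\le\theta\cE(\varphi)+C\theta^{-1}\ell\,\cC(\varphi)$. Bounding the left side from below by \eqref{Au} gives \eqref{c2}.
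\end{proof}

Since $z^-=\xi_\delta-\min\{\xi_\delta,\delta h(u)\}$, inequality \eqref{c1} implies
\begin{equation}\label{zm}
\cQ(z^-)\le C\,\cN_\delta(\xi_\delta).
\end{equation}
Subcriticality is used only through part (a) of the next lemma.

\begin{lemma}\label{aux}
\emph{(a)} Let $O\subset S$ satisfy $\int_{O\cap\{u>1\}}Vu^2\le R_1$. Then for $v\in\cF$ and $\eps>0$,
\[
\int_OVv^2\le C_{R_1}\big(\|v\|_{L^{p+1}(S)}^2+\|v\|_S^2\big)\le\eps\,\cE(v)+C_{R_1,\eps}\|v\|_S^2 .
\]
\emph{(b)} If $\varphi\in\cF$ and $0\le\varphi\le\xi_\delta$, then $\min\{\varphi,nu\}\to\varphi$ in $\cF$ as $n\to\infty$.
\end{lemma}

\begin{proof}
(a) We have $V\le C$ on $\{u\le1\}$, and $V^{(p+1)/(p-1)}\le CVu^2$ on $\{u>1\}$. H\"older's inequality gives the first bound. The second follows from \eqref{sob} by interpolation, since $p+1<r$.

(b) The functions $w_n=(\varphi-nu)^+$ tend to zero in $L^2$. By \eqref{Au}, $Au\ge-C_tu$ on $\{\varphi>0\}$, where $C_t$ depends on $\|u(t)\|_\infty$. Since $nu<\varphi$ on $\{w_n>0\}$, \eqref{sv} gives
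\[
\cE(w_n)\le\cE(\varphi-nu,w_n)\le\cE(\varphi,w_n)+C_t\int\varphi w_n .
\]
Thus $w_n$ is bounded in $\cF$ and tends weakly to zero. The same inequality then gives $\cE(w_n)\to0$.
\end{proof}

We now use the bound on the deficit. For $0\le\psi\in\cF$,
\[
-D_0\le E(u-\psi)-E(u)=\frac12\cE(\psi)+\int z\psi-\int\big(G(u-\psi)-G(u)+g(u)\psi\big).
\]
Since $f$ and $h$ are convex on $\R$, Taylor's formula yields
\begin{equation}\label{def}
\int_Sb\,h'(u-\psi)\psi^2\le\cQ(\psi)+2\int z\psi+2D_0 .
\end{equation}

\begin{lemma}\label{stab}
For every $\eps\in(0,\frac14)$ there are $\delta\in(0,\frac12]$ and $C$ with the following property. If $\varphi\in\cF$, $0\le\varphi\le\xi_\delta$ and $Z=\{z\le-10\Lambda\delta h(u)\}$, then
\begin{equation}\label{st}
(1-4\eps)\int V\varphi^2+10\eps\int_ZV\varphi^2\le(1+\eps)\,\cQ(\varphi)+C\cR(\varphi).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{aux}(b) we may assume that $\phi=\varphi/u$ is bounded.

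\emph{Step 1 (Truncations).} Fix $\sigma\in(0,1)$ with $(1-\sigma)^{a_1}\ge1-\eps$. For $\theta>0$ let $\Phi(\tau)=\min\{(\tau-\theta)^+,\sigma\}$. Direct integration gives
\[
I_1:=\int_0^\infty\frac{\Phi'(\tau)^2}\tau\,d\tau=\log\Big(1+\frac\sigma\theta\Big),\qquad
I_2:=\int_0^\infty\frac{\Phi(\tau)^2}{\tau^3}\,d\tau=I_1-\frac\sigma{\sigma+\theta},
\]
\[
I_3:=\int_0^\infty\frac{\Phi(\tau)}{\tau^3}\,d\tau=\frac\sigma{2\theta(\sigma+\theta)} .
\]
Choose $\theta$ so small that $I_1\ge1/\eps$ and $\delta:=\eps I_1/(2I_3)\le\frac12$. Then $I_2\ge(1-\eps)I_1$.

For $\lambda>0$ put
\[
\psi_\lambda=u\,\Phi(\lambda\phi)=\min\{(\lambda\varphi-\theta u)^+,\sigma u\}\in\cF,\qquad O_\lambda=S\cap\{\lambda\phi>\theta\},\qquad\pi(\lambda)=\int_{O_\lambda}Vu^2 .
\]
Write $\langle\,\cdot\,\rangle$ for the integral over $(0,\infty)$ with respect to $\lambda^{-3}d\lambda$. Then
\begin{equation}\label{av}
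\langle\psi_\lambda^2\rangle=I_2\varphi^2,\qquad\langle h(u)\psi_\lambda\rangle=I_3W\varphi^2,\qquad\langle\pi(\lambda)\rangle=\frac1{2\theta^2}\int V\varphi^2 .
\end{equation}
For $\phi\ge\tilde\phi$ the Cauchy--Schwarz inequality gives
\[
(\Phi(\lambda\phi)-\Phi(\lambda\tilde\phi))^2\le\lambda^2(\phi-\tilde\phi)\int_{\tilde\phi}^\phi\Phi'(\lambda\tau)^2\,d\tau ,
\]
and so $\langle(\Phi(\lambda\phi)-\Phi(\lambda\tilde\phi))^2\rangle\le I_1(\phi-\tilde\phi)^2$. Applying \eqref{gs} first to $\Phi(\lambda\phi)$ and then to $\phi$, we obtain
\[
\langle(\psi_\lambda-\tilde\psi_\lambda)^2\rangle\le I_1(\varphi-\tilde\varphi)^2-(I_1-I_2)(u-\tilde u)(u\phi^2-\tilde u\tilde\phi^2).
\]
By \eqref{two} and Fatou's lemma, $\langle\cE(\psi_\lambda)\rangle\le I_1\cE(\varphi)-(I_1-I_2)\int(Au)\varphi^2/u$. Since $0\le I_1-I_2\le1$, \eqref{Au} and \eqref{av} give
\begin{equation}\label{avq}
\langle\cQ(\psi_\lambda)\rangle\le I_1\cQ(\varphi)+C\cR(\varphi).
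\end{equation}

\emph{Step 2 (Removing $D_0$).} Let $O$ be the union of those $O_\lambda$ for which $\pi(\lambda)\le D_0/\theta^2$. The sets $O_\lambda$ increase with $\lambda$, so $\int_OVu^2\le D_0/\theta^2$. We claim that for every $\lambda>0$,
\begin{equation}\label{slice}
(1-\eps)\int_{S\setminus O}V\psi_\lambda^2+20\Lambda\delta\int_{(Z\cap S)\setminus O}h(u)\psi_\lambda\le\cQ(\psi_\lambda)+2\delta\int h(u)\psi_\lambda+2\theta^2\pi(\lambda).
\end{equation}
If $\pi(\lambda)\le D_0/\theta^2$, the left side vanishes. Otherwise $D_0<\theta^2\pi(\lambda)$, and \eqref{slice} follows from \eqref{def}. Here we use that $h'(u-\psi_\lambda)\ge(1-\eps)h'(u)$, and that $z\le\delta h(u)(1-10\Lambda1_Z)$ on $\{\psi_\lambda>0\}$.

Apply $\langle\,\cdot\,\rangle$ to \eqref{slice} and divide by $I_1$. By \eqref{av}, \eqref{avq} and the bounds $W\le V\le\Lambda W$ on $S$,
\[
(1-2\eps)\int_{X\setminus O}V\varphi^2+10\eps\int_{Z\setminus O}V\varphi^2\le\cQ(\varphi)+2\eps\int V\varphi^2+C\cR(\varphi).
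\]
Lemma \ref{aux}(a) gives $4\int_OV\varphi^2\le\eps\cE(\varphi)+C\|\varphi\|_S^2$. Adding the two inequalities proves \eqref{st}.
\end{proof}

In setting (I) the remainder $\cR(\varphi)$ is just $\|\varphi\|^2$. In setting (II) we remove its bulk part by cutting $\xi_\delta$ off near the interface, at a distance that depends on $u$.

\begin{lemma}\label{cut}
Let $\delta\in(0,1)$, $\xi=\xi_\delta$ and $\eps>0$. There is $\varphi\in\cF$ with $0\le\varphi\le\xi$ and $\varphi=\xi$ on $S$ such that
\[
\cN_\delta(\varphi)\le\cN_\delta(\xi)+\eps\cM_\delta+C_\eps\|\xi\|_S^2,\qquad\cR(\varphi)\le\eps\cM_\delta+C_\eps\|\xi\|_S^2 .
\]
\end{lemma}

\begin{proof}
In setting (I) take $\varphi=\xi$. In setting (II) let $w=\max\{1,W\}^{1/2}$, and define $\tau_0>0$ by $h(\tau_0)=\tau_0$. Then $w$ is a bounded element of $W^{1,2}(\Omega)$, and $|\nabla\log w|\le a_11_{\{u>\tau_0\}}|\nabla u|/u$.

\emph{Step 1 (A gradient bound).} We show that
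\begin{equation}\label{G}
\mathcal G:=\int_\Omega\big(|\nabla\xi|^2+\xi^2|\nabla\log w|^2\big)dx\le C\,\cN_\delta(\xi).
\end{equation}
Only the second term needs proof. Write $\xi=\zeta+z^-$ with $\zeta=\min\{\xi,\delta h(u)\}$, and let $\hat\xi=\xi\min\{1,(2u/\tau_0-1)^+\}$. Then $h'(u)\hat\xi\in\cF$, so $\cC(\hat\xi)=\cE(u,h'(u)\hat\xi)-\cE(h(u),\hat\xi)$. The interface terms in this expression are nonnegative, as in \eqref{cc}. The chain rule in $\Omega$ and $h''(\tau)\ge a_0h(\tau)/\tau^2$ therefore give
\[
\delta\,\cC(\xi)\ge\delta\,\cC(\hat\xi)\ge\delta\int_\Omega h''(u)\,\hat\xi\,\bD\nabla u\cdot\nabla u\,dx\ge c\int_{\{u>\tau_0\}}\zeta^2\,\frac{|\nabla u|^2}{u^2}\,dx .
\]
For $z^-$, put $y=\min\{z^-,nu\}$, so that $y^2/u\in\cF$. On $\{z<0\}$ we have $Au+1_{X\setminus S}f'(u)u\ge0$, because $f(u)\le uf'(u)$. Using \eqref{gs} on $\Sigma$ and the chain rule in $\Omega$,
\[
0\le\cQ(u,y^2/u)\le\cQ(y)-c\int_\Omega\Big|\nabla y-\frac yu\nabla u\Big|^2dx .
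\]
Thus $\int_\Omega y^2|\nabla u|^2u^{-2}dx\le C\cQ(y)$. Let $n\to\infty$ by Lemma \ref{aux}(b), and apply \eqref{zm}. This proves \eqref{G}.

\emph{Step 2 (The cutoff).} For an integer $L\ge1$ put
\[
\chi=\min\Big\{1,\Big(\frac1L\log_2\frac1{wd_\Sigma}-1\Big)^+\Big\},\qquad\varphi=\chi\xi .
\]
Then $\chi=1$ where $wd_\Sigma\le4^{-L}$, in particular near $\Sigma$, and $\chi=0$ where $wd_\Sigma\ge2^{-L}$. Since $\chi$ is a bounded element of $W^{1,2}(\Omega)$, we have $\varphi\in\cF$. On each of the $L$ sets $\{2^{-j-1}<wd_\Sigma\le2^{-j}\}$, $L\le j<2L$,
\[
|\nabla\chi|\le CL^{-1}(|\nabla\log w|+2^jw).
\]
Apply \eqref{layer} to $\xi$ and $2^jw$ for these $j$. Since $1+W\le2w^2$, we get
\[
\int_\Omega\big(\xi^2|\nabla\chi|^2+(1+W)\varphi^2\big)dx\le\frac CL\,\mathcal G+C_L\int_\Sigma w^{\alpha_0}\xi^2\,d\mu .
\]
On $\Sigma$ we have $w^2\le1+V$, and $\alpha_0<2$. Given $\eps'>0$, choose $L$ large and then apply Young's inequality. By \eqref{G} the right side is at most $\eps'\cM_\delta+C_{\eps'}\|\xi\|_S^2$. Finally, $\cC(\varphi)\le\cC(\xi)$, and $\varphi$ and $\xi$ have the same trace. Hence
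\[
\cN_\delta(\varphi)\le\Big(1+\frac\eps2\Big)\cN_\delta(\xi)+C\Big(1+\frac1\eps\Big)\int_\Omega\xi^2|\nabla\chi|^2dx .
\]
A small choice of $\eps'$ gives both assertions.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
\emph{Step 1 (A small $\delta$).} Let $C_1=400\Lambda^2(1+10\Lambda)C_0$. Fix $\eps_0\in(0,\frac14)$ with $C_1\eps_0\le1$, and let $\delta_0$ and $Z$ be given by Lemma \ref{stab} for $\eps_0$. Let $\varphi\in\cF$ with $0\le\varphi\le\xi_{\delta_0}$. Off $Z$ we have $\varphi\le\ell h(u)$ with $\ell=(1+10\Lambda)\delta_0$. So \eqref{c2}, with $\theta=1/(20\Lambda)$, gives
\[
10\int_{X\setminus Z}V\varphi^2\le\cE(\varphi)+C_1\delta_0\,\cC(\varphi)+C\cR(\varphi).
\]
Multiply by $\eps_0$ and add \eqref{st}. The result is
\begin{equation}\label{first}
\int V\varphi^2\le\frac{1+2\eps_0}{1+6\eps_0}\,\cN_{\delta_0}(\varphi)+C\cR(\varphi).
\end{equation}

\emph{Step 2 (Increasing $\delta$).} Fix $\delta_*\in(\delta_0,1)$ and put $\theta=(1-\delta_*)/(4\Lambda)$. Choose equally spaced numbers $\delta_0<\delta_1<\dots<\delta_n=\delta_*$, with spacing $\ell\le\delta_0\theta^2/C_0$. Write $\xi_j,\cN_j,\cM_j$ for $\xi_{\delta_j},\cN_{\delta_j},\cM_{\delta_j}$.

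Let $j\ge1$ and $\varphi\in\cF$ with $0\le\varphi\le\xi_j$. If $\zeta=\min\{\varphi,\ell h(u)\}$, then $0\le\varphi-\zeta\le(\xi_j-\ell h(u))^+=\xi_{j-1}$. By \eqref{c2},
\begin{equation}\label{next}
\int V\varphi^2\le2\int V\zeta^2+2\int V\xi_{j-1}^2\le\frac12\,\cN_j(\varphi)+C\cR(\varphi)+2\cM_{j-1}.
\end{equation}

\emph{Step 3 (The $L^2$ bound).} Set $\cM_{-1}=0$. In \eqref{first} and \eqref{next} the coefficient of $\cN_j(\varphi)$ is at most $1-4c$ for some $c>0$. Take $\varphi$ from Lemma \ref{cut} with a sufficiently small parameter. Since $V$ vanishes off $S$, we obtain for $0\le j\le n$
\[
\int V\xi_j^2\le(1-4c)\,\cN_j(\xi_j)+c\,\cM_j+C\|\xi_j\|_S^2+2\cM_{j-1}.
\]
This is the same as
\[
(1-2c)\Big(\cN_j(\xi_j)-\int V\xi_j^2\Big)\ge c\,\cM_j-C\|\xi_j\|_S^2-2\cM_{j-1}.
\]
Insert it in \eqref{ev} and sum with weights $\eta^j$, where $\eta>0$ is small. Then $H=\sum_j\eta^j\|\xi_j\|^2$ satisfies
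\begin{equation}\label{H}
H'+c\sum_j\eta^j\cM_j\le C\sum_j\eta^j\|\xi_j\|_S^2 .
\end{equation}
Proposition \ref{loc} bounds $H(t_0)$. If $t_1<\infty$, Gronwall's lemma bounds $H$ on $[t_0,\min\{T,t_1\})$.

If $m(X)<\infty$, the bound is uniform in time. To see this, write $\xi_j=\zeta+z^-$ with $\zeta=\min\{\xi_j,\delta_jh(u)\}$, and let $\eps'>0$. On $S\cap\{V\le1/\eps'\}$ we have $\zeta\le h(u)\le C_{\eps'}$, so $\|\zeta\|_S^2\le\eps'\int V\xi_j^2+C_{\eps'}$. Taking $\psi=\eps'z^-$ in \eqref{def} gives $\|z^-\|^2\le\eps'\cQ(z^-)+D_0/\eps'$. By \eqref{zm},
\[
\|\xi_j\|_S^2\le C\eps'\cM_j+C_{\eps'} ,
\]
and then $\|\xi_j\|^2\le C(\cM_j+1)$ by \eqref{sob}. For small $\eps'$, \eqref{H} becomes $H'+c'H\le C$ with $c'>0$.

In both cases we have shown, for every $\delta_*<1$, that
\begin{equation}\label{L2}
\|\xi_{\delta_*}(t)\|\le C,\qquad t_0\le t<\min\{T,t_1\}.
\end{equation}

\emph{Step 4 (The $L^\infty$ bound).} Let $\eps$ be as in the theorem. Put $\delta=1-\eps$, $\delta_*=1-\eps/2$, $\xi=\xi_\delta$ and $O=S\cap\{\xi>0\}$. On $O$ we have $\eps h(u)\le2\xi_{\delta_*}$, and on $\{u>1\}$ we have $Vu^2\le Ch(u)^2$. By \eqref{L2}, Lemma \ref{aux}(a) applies to $O$ with $R_1$ independent of $t$. For $k\ge4$ let $v=\xi^{k/2}$ and $Y_k=\int\xi^k$. Then \eqref{ev} gives
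\[
Y_k'+Y_k+2\,\cE(v)\le Ck\big(\|v\|_{L^{p+1}(S)}^2+\|v\|^2\big).
\]
Interpolate the two norms between $L^1$ and $L^r(S)$ or $L^{r_0}(X)$, respectively. By \eqref{sob} and Young's inequality, the right side is at most $\cE(v)+Ck^a\|v\|_{L^1}^2$, with $C$ and $a$ independent of $k$. Therefore
\[
\sup_tY_k\le\max\Big\{Y_k(t_0),\ Ck^a\big(\sup_tY_{k/2}\big)^2\Big\}.
\]
We iterate over $k=2^i$, as in \cite{Ali}. The product of the numbers $(C2^{ia})^{2^{-i}}$ converges, $Y_2$ is bounded by \eqref{L2}, and $Y_k(t_0)^{1/k}\le\|\xi(t_0)\|+\|\xi(t_0)\|_\infty\le C$. Hence $\|\xi(t)\|_\infty\le C$, which is \eqref{mainineq}.
\end{proof}

\section{Blow-up results}\label{s5}

Let $\Psi(M)=\int_M^\infty d\tau/h(\tau)$. This is the lifespan of the solution of $y'=h(y)$ with $y(0)=M$.

\begin{theorem}\label{rate}
Assume \emph{(H)}, \emph{(F)}, and either \emph{(I)} or \emph{(II)}. Let $u$ solve \eqref{eq} with $0\le u_0\in L^2\cap L^\infty$.
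\begin{enumerate}
\item[(a)] If $T<\infty$, then $\|u(t)\|_\infty$ is increasing near $T$, and
\[
1\le\liminf_{t\uparrow T}\frac{\Psi(\|u(t)\|_\infty)}{T-t}\le\limsup_{t\uparrow T}\frac{\Psi(\|u(t)\|_\infty)}{T-t}\le b_1 .
\]
For $b=1$ the quotient thus tends to $1$. If moreover $h(\tau)=\tau^p$, then \eqref{i2} holds.
\item[(b)] If $m(X)<\infty$ and $T=\infty$, then $\sup_{t\ge0}\|u(t)\|_\infty$ is bounded in terms of $\|u_0\|_\infty$.
\item[(c)] The map $u_0\mapsto T\in(0,\infty]$ is continuous on the nonnegative cone of $L^2\cap L^\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $M(t)=\|u(t)\|_\infty$. Apply Theorem \ref{main} with $\eps<\frac12$ and $t_0=t_R$, and define $M_\eps$ by $\eps h(M_\eps)=C$. For a.e.\ $x$ the function $u(\cdot,x)$ is locally absolutely continuous. Once it exceeds $M_\eps$ after the time $t_0$, it satisfies $\partial_tu\ge(1-2\eps)h(u)$ up to the time $\min\{T,t_1\}$. Hence, if $t_0\le t<\min\{T,t_1\}$ and $M(t)>M_\eps$, then $M$ is increasing on $[t,\min\{T,t_1\})$ and
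\begin{equation}\label{life}
(1-2\eps)\big(\min\{T,t_1\}-t\big)\le\Psi(M(t)).
\end{equation}

(a) Take $t_1=T+1$. Since $M(t)\to\infty$ and $\eps$ is arbitrary, \eqref{life} gives the lower bound. Duhamel's formula gives $M(\tau)\le M(t)+b_1\int_t^\tau h(M)$ for $\tau>t$. Comparison with $y'=b_1h(y)$ yields $\Psi(M(t))\le b_1(T-t)$.

(b) Take $t_1=\infty$. Then \eqref{life} forces $M(t)\le M_\eps$ for all $t\ge t_0$.

(c) Let $u_{0,n}\to u_0$. Continuous dependence gives $\liminf T_n\ge T$, and $M_n(t)\to M(t)$ for $t<T$. If $T<\infty$, take $t_1=T+1$ and $\eps=\frac14$. The number $M_\eps$ does not depend on $n$. For $t$ close to $T$, \eqref{life} therefore gives $\limsup_n\min\{T_n,T+1\}\le t+2\Psi(M(t))$. Now let $t\uparrow T$.
\end{proof}

\begin{corollary}\label{trans}
Consider \eqref{p1}--\eqref{p2} in the framework of Section \ref{s22}, and assume \emph{(H)} and \eqref{sub}. Suppose that either $f$ satisfies \emph{(F)}, or $f=-h$ and $(N-2)p<N+2$. Then every solution with bounded nonnegative data satisfies \eqref{mainineq}, both in the bulk and on the interface. It is either global and bounded, or it blows up at a time $T$ with $\Psi(\|u(t)\|_\infty)/(T-t)\to1$.
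\end{corollary}

\begin{proof}
The first case is setting (II). In the second case Lemma \ref{emb}(a) and the Sobolev embedding in $\Omega$ give $\cF\hookrightarrow L^r(X,m)$ for some $r>p+1$. So we are in setting (I).
\end{proof}

\begin{remark}
By \cite[Section 2.4]{Dav}, setting (I) contains every symmetric submarkovian semigroup with
\[
\|e^{-tA}\|_{L^1\to L^\infty}\le Ct^{-\nu/2}\quad(0<t\le1),\qquad(\nu-2)p<\nu+2 .
\]
One may take $\nu=N$ for $-\operatorname{div}(\bD\nabla\,\cdot\,)$ with Dirichlet conditions on any open subset of $\R^N$. One may take $\nu=N/s$ for $(-\Delta)^s$ and for measurable symmetric kernels comparable to its kernel, on $\R^N$ or with exterior Dirichlet conditions. For Brownian motion on a Sierpi\'nski gasket or carpet, $\nu$ is the spectral dimension.
\end{remark}

\begin{remark}
The condition $r>p+1$ in (I) cannot be weakened to $r=p+1$. Let $A$ be the Dirichlet Laplacian in a ball, $N\ge3$, and $h(\tau)=\tau^p$ with $p\ge(N+2)/(N-2)$. Then there are global solutions with uniformly bounded data and arbitrarily large supremum; see \cite[Section 2.1]{QS}. So Theorem \ref{rate}(b) fails, and with it Theorem \ref{main}. We do not claim that \eqref{sub} is necessary for each individual interface.
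\end{remark}

We close by extending the local result of Giga and Kohn to measurable coefficients. The last step of the proof follows the idea of their nondegeneracy theorem \cite{GK3}.

\begin{theorem}\label{prof}
Let $A=-\operatorname{div}(\bD\nabla\,\cdot\,)$ with Dirichlet conditions on an arbitrary open set $\Omega\subset\R^N$, and let $p>1$ with $(N-2)p<N+2$. Let $u$ solve $\partial_tu+Au=u^p$ with $0\le u_0\in L^2\cap L^\infty$ and $T<\infty$. If $a\in\Omega$ and $u$ is unbounded in every neighborhood of $(T,a)$, then
\[
(T-t)^{1/(p-1)}\,u\big(t,a+y\sqrt{T-t}\big)\to\kappa\qquad\text{as }t\uparrow T,
\]
locally uniformly in $y\in\R^N$.
\end{theorem}

\begin{proof}
We use three classical facts \cite{Ar}. Bounded solutions obey interior H\"older estimates. The heat kernel has a Gaussian upper bound, and it has a Gaussian lower bound on small interior balls for small times. Finally, $e^{-tA}1\to1$ locally uniformly in $\Omega$ as $t\downarrow0$.

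\emph{Step 1 (A dichotomy).} Put $\gamma=1/(p-1)$, $w=(T-t)^\gamma u$ and $\bar w(t)=e^{-(T-t)A}w(t)$. By Duhamel's formula,
\begin{equation}\label{wb}
(T-t)\,\partial_t\bar w=e^{-(T-t)A}(w^p-\gamma w).
\end{equation}
Theorem \ref{rate} gives $w\le\kappa+o(1)$ uniformly as $t\uparrow T$. Since $\kappa^{p-1}=\gamma$, also $w^p-\gamma w\le o(1)$.

Fix a small ball $B$ centered at $a$, and let $t_n\uparrow T$ and $x_n\in B$. Along a subsequence, the functions $y\mapsto w(t_n,x_n+y\sqrt{T-t_n})$ converge locally uniformly to a continuous function $w_\infty:\R^N\to[0,\kappa]$. By the kernel bounds, $\bar w(t_n,x_n)$ tends to $0$ (or to $\kappa$) if and only if $w_\infty\equiv0$ (or $w_\infty\equiv\kappa$). Suppose that the right side of \eqref{wb} at $(t_n,x_n)$ has a nonnegative lower limit. Then the lower kernel bound forces $w_\infty^p=\gamma w_\infty$, so $w_\infty\equiv0$ or $w_\infty\equiv\kappa$ by continuity.

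Consequently, for each $\eps\in(0,\kappa/2)$ there are $c_\eps>0$ and $t_\eps<T$ such that
\begin{equation}\label{drop}
(T-t)\,\partial_t\bar w(t,x)\le-c_\eps\quad\text{whenever }t\ge t_\eps,\ x\in B,\ \eps\le\bar w(t,x)\le\kappa-\eps .
\end{equation}
If $\bar w(t,a)\to\kappa$, the theorem follows. Otherwise $\bar w(t_*,a)<\kappa-\eps$ for some $\eps$ and some $t_*\ge t_\eps$. By continuity the same holds for all $x$ near $a$. Since $\int^Tdt/(T-t)=\infty$, \eqref{drop} shows that $\bar w\to0$ uniformly near $a$. Hence $w\to0$ uniformly near $a$.

\emph{Step 2 (Excluding the limit zero).} Let $v$ be a subsolution of the linear equation near $(T,a)$ with $v\le C(T-t)^{-\gamma}$. We claim that $v$ is bounded above near $(T,a)$. Let $U$ solve the linear equation in a small ball about $a$, with lateral values $1$ and initial values $0$, and set $U=0$ for $t\le0$. The Gaussian upper bound gives $U\le Ce^{-c/t}$ on the concentric ball of half the radius. There the maximum principle yields
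\[
v(t,x)\le C+C\sum_{j\ge j_0}2^{j\gamma}\,U(t-T+2^{-j},x)\le C+C\sum_{j\ge j_0}2^{j\gamma}e^{-c2^j}<\infty ,
\]
which proves the claim.

Now suppose that $w\to0$ uniformly near $a$. Then $u^{p-1}\le1/(2p(T-t))$ near $(T,a)$, so the claim applies to $v=(T-t)^{1/(2p)}u$. Thus $u^p\le C(T-t)^{-1/2}$ in a smaller neighborhood. There the claim applies to $v=u+2C(T-t)^{1/2}$. So $u$ is bounded near $(T,a)$, contrary to the hypothesis.
\end{proof}

\end{document}
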